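# The Helfrich functional as the Γ-limit of a Ginzburg–Landau energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive Helfrich's functional, with explicit bending rigidity, negative Gauss-rigidity and spontaneous curvature, as a Γ-limit of the sextic Gompper–Schick energy for amphiphilic mixtures. In dimensions two and three the Γ-limit is the relaxed functional on every set. On sets of class $C^2$ the result holds in all dimensions. We also find all the coefficients for which the model has a stable flat interface without surface tension.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded open set with smooth boundary. The Helfrich energy of a set $E\Subset\Omega$ of class $C^2$ is

$$\mathcal W(E)=\int_{\partial E}\Big[\frac{\varkappa_b}{2}(H-H_0)^2+\varkappa_GK+\sigma_0\Big]d\mathcal H^{n-1},\tag{1.1}$$

where $H$ is the sum of the principal curvatures and $K$ the sum of their pairwise products. This functional describes a surfactant film as a surface. At the scale of the film's thickness $\varepsilon$, the standard description is the Ginzburg–Landau theory of Gompper and Schick [16]. In its usual polynomial form it reads

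$$\mathcal G_\varepsilon(u)=\frac1{\varepsilon^3}\int_\Omega\Big[\varepsilon^4(\Delta u)^2+\varepsilon^2(g_0+g_2u^2)|\nabla u|^2+(1-u^2)^2(f_0+f_2u^2)\Big]dx,\quad f_2>0.\tag{1.2}$$

The phases $u=\pm1$ are water and oil. The surfactant makes $g_0$ negative, and the normalization is the one at which bending energy is of order one.

Gompper and Zschocke [17] obtained (1.1) from this theory by expanding the energy of large spheres and cylinders. They also found that neighbouring interfaces attract each other. Gompper and Kraus [15] observed that the distortion of the profile lowers $\varkappa_b$. To our knowledge these computations have not been turned into a convergence theorem. The difficulty is that each term of (1.2) has size $\varepsilon^{-2}$ on an interface, and the cancellation must be controlled for arbitrary $u$. The Γ-convergence results for second order energies with a negative gradient term [6, 7] concern positive tension, and their limit is the perimeter.

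More is known about functionals designed to approximate curvature. Set $W(s)=\frac12(1-s^2)^2$ and

$$\mu^\varepsilon_u=\Big(\frac\varepsilon2|\nabla u|^2+\frac{W(u)}\varepsilon\Big)\mathcal L^n,\qquad \mathcal P_\varepsilon(u)=\mu_u^\varepsilon(\Omega),\qquad \mathcal H_\varepsilon(u)=\frac1\varepsilon\int_\Omega\Big(\varepsilon\Delta u-\frac{W'(u)}\varepsilon\Big)^2dx.$$

A modified conjecture of De Giorgi [10, 4] states that $\mathcal P_\varepsilon+\mathcal H_\varepsilon$ converges, on smooth sets, to a multiple of area plus Willmore energy. It was proved in [24] for $n\le3$ (see also [21] for $n=2$), and recently in [13] for all $n$. Bellettini and Mugnai [3] added a term involving $\nabla u/|\nabla u|$ and obtained (1.1) on smooth sets, for $n=3$ and $H_0=0$. They left open the full Γ-limit and the case $H_0\neq0$. They also pointed out that their theorem is not a derivation from a mesoscopic model, such as the one given in [22] for planar bilayers.

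On nonsmooth sets, $\mathcal P_\varepsilon+\mathcal H_\varepsilon$ does not converge to the relaxed functional when $n=2$, because diffuse interfaces can cross (see [5]). The approximations of [2, 12, 20] avoid this defect by using the normal to the level sets, so their integrands are not smooth.

In this paper we derive (1.1) from (1.2). The relevant coefficients are

$$g_0=2\theta-4,\quad g_2=12-10\theta,\quad f_0=2\theta,\quad f_2=4-10\theta.\tag{1.3}$$

For these, an integration by parts turns (1.2) into

$$\mathcal G^\theta_\varepsilon(u)=\mathcal H_\varepsilon(u)+\frac{4\theta}{\varepsilon^2}\int_\Omega(1-5u^2)\,d\mu^\varepsilon_u.$$

We allow a small asymmetry between the phases and a small residual tension, and consider

$$\mathcal F_\varepsilon(u)=\mathcal G_\varepsilon^\theta(u)+\frac{4b}{\varepsilon}\int_\Omega u\,d\mu_u^\varepsilon+\sigma\mathcal P_\varepsilon(u).\tag{1.4}$$

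The term containing $b$ has the form of the cross term in the spontaneous curvature model of [11]. Our results are, roughly, the following.

(*Admissible coefficients*, see Theorem 4.6). The model (1.2) has a stable flat interface of zero energy if and only if, up to a dilation, (1.3) holds with $0\le\theta<2/5$. The endpoint $\theta=0$ is De Giorgi's functional.

(*Compactness*, see Theorem 4.1). For $0<\theta<2/5$, a phase field of bounded energy can be replaced by a sharp interface with almost no more Helfrich energy, outside a small exceptional set.

(*Γ-limit on smooth sets*, see Theorem 4.2). For every $n$, $\mathcal F_\varepsilon$ Γ-converges on sets of class $C^2$ to (1.1), with $\varkappa_G=-\frac83\theta$ and with $\varkappa_b$ given by a linear one-dimensional problem.

(*Full Γ-limit*, see Theorem 4.3). For $n=2,3$ the Γ-limit is the relaxation of (1.1) on every set, and minimum problems converge. Letting $\theta\to0$ slowly gives a polynomial approximation of the relaxed Willmore functional (Corollary 4.5).

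The proof starts from an identity that writes $\mathcal G_\varepsilon^\theta$ as a sum of squares of a variant of the tensor introduced in [3]. Instead of the level sets of $u$, we then use the zero set of a mollification at a scale $L\varepsilon$. Its curvature satisfies a pointwise estimate with the sharp constant. For $n=3$ the estimate fails only in boundedly many small balls, which can be cut out.

Sections 2 and 3 contain the notation and the known facts we need. The results are stated in Section 4 and proved in Sections 5–8. Section 9 contains some comments.

## 2. Notation

### 2.1. Differential geometry

We set $m=n-1$. If $\nu$ is the unit normal of a hypersurface (the outer normal, for a boundary), then $P=\mathrm{Id}-\nu\otimes\nu$ and $A$ is the tangential gradient of $\nu$, a symmetric $n\times n$ matrix. Thus $H=\operatorname{tr}A$ and $2K=H^2-|A|^2$.

### 2.2. Definitions of $r$, $Y$, $w$ and $N$

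Phase fields satisfy $u-1\in H_0^2(\Omega)\cap L^6(\Omega)$ and are extended by $1$ outside $\Omega$. The functionals are $+\infty$ on the rest of $L^1(\Omega)$. The Gagliardo–Nirenberg inequality gives $\nabla u\in L^3$, which justifies the integrations by parts below. We put

$$p=p(u)=1-u^2,\qquad r=|\nabla u|,\qquad \nu=\nabla u/r\quad(\nu=e_n\text{ where }r=0),$$
$$Y=r-p,\qquad w=\Delta u+2up,\qquad N=\nabla^2u+2ur\,\nu\otimes\nu.$$

Note that $\operatorname{tr}N-w=2uY$. After the change of variables $x\mapsto x/\varepsilon$, the three functionals in (1.4) are

$$\varepsilon^{n-3}\!\int\big[w^2+2\theta(1-5u^2)(r^2+p^2)\big],\qquad b\,\varepsilon^{n-2}\!\int pw,\qquad \frac\sigma2\,\varepsilon^{n-1}\!\int(r^2+p^2).\tag{2.1}$$

### 2.3. The limit functional

Let $q(t)=\tanh t$ and $c_0=\int\dot q^2\,dt=\frac43$. For a symmetric matrix $N$ and $Y\in\mathbb R$ define

$$\mathfrak q_t(N,Y)=(1-2\theta)(\operatorname{tr}N-2qY)^2+\theta(\operatorname{tr}N)^2+\theta|N|^2+6\theta\dot qY^2.$$

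For a symmetric $A$ with $Ae_n=0$, let

$$Q(A)=\min_{y\in H^1(\mathbb R)}\int_{\mathbb R}\mathfrak q_t(\dot qA+\dot y\,e_n\otimes e_n,\,y)\,dt.\tag{2.2}$$

After integration by parts, the integral equals

$$c_0\theta|A|^2+c_0(1-\theta)H^2+4\theta H\langle q\dot q,y\rangle+\langle\mathcal Ly,y\rangle,\qquad \mathcal L=-\frac{d^2}{dt^2}+4-8\theta-(2-10\theta)\dot q.$$

For $0\le\theta<2/5$ the potential in $\mathcal L$ is at least $4/5$. The minimizer is therefore $Hy_\theta$, where $y_\theta=-2\theta\mathcal L^{-1}(q\dot q)$ decays exponentially together with its derivatives. Hence

$$Q(A)=c_0\theta|A|^2+(\kappa-c_0\theta)H^2=\kappa H^2-2c_0\theta K,\qquad\kappa=c_0-4\theta^2\langle q\dot q,\mathcal L^{-1}(q\dot q)\rangle.\tag{2.3}$$

Since $\|q\dot q\|_2^2=4/15$, we have $c_0(1-\theta^2)\le\kappa\le c_0$. We use the first expression in (2.3) to define $Q$ on all matrices, and set

$$h(A)=Q(A)+c_0(bH+\sigma),\qquad\mathcal W(E)=\int_{\partial E}h(A)\,d\mathcal H^m.$$

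This is (1.1) with $\varkappa_b=2\kappa$, $\varkappa_G=-2c_0\theta$ and $H_0=-c_0b/\varkappa_b$.

For $E\subset\Omega$ and a finite measure $\mu$ on $\overline\Omega$, let $\overline{\mathcal W}(E,\mu)$ be the infimum of $\liminf_k\mathcal W(E_k)$ over all smooth $E_k\Subset\Omega$ with $\chi_{E_k}\to\chi_E$ in $L^1$ and $\mathcal H^m\llcorner\partial E_k\rightharpoonup\mu$. Dropping the last condition defines the $L^1$-relaxation $\overline{\mathcal W}(E)$.

## 3. Preliminary known results

**(A)** [19] If $\varepsilon_k\to0$ and $\mathcal P_{\varepsilon_k}(u_k)$ is bounded, a subsequence of $u_k$ converges in $L^1$ to $1-2\chi_E$, with $E$ of finite perimeter.

**(B)** [18, Theorem 4.4.2] Let $V_k\rightharpoonup V$ be finite measures on a compact set, and let $\int|A_k|^2dV_k$ be bounded. Then along a subsequence $A_kV_k\rightharpoonup AV$ with $A\in L^2(V)$. Moreover $\int h(A)\,dV\le\liminf\int h(A_k)\,dV_k$ for every nonnegative, strictly convex, superlinear $h$.

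**(C)** [9, Theorem 10.22] On a separable metric space, Γ-convergence is metrizable in the class of lower semicontinuous functionals that dominate a fixed functional with compact sublevel sets.

## 4. Statements of the main results

Except in Theorem 4.6, we assume

$$0<\theta<\tfrac25,\qquad b\in\mathbb R,\qquad\sigma>C_\theta b^2.$$

The constant $C_\theta$, fixed after Lemma 5.1, depends only on $\theta$ and $n$.

**Theorem 4.1 (Equicoercivity and sharp competitors).** *There is $c>0$ such that $\mathcal F_\varepsilon\ge c(\mathcal G_\varepsilon^\theta+\mathcal P_\varepsilon)$, and $\mathcal G_\varepsilon^\theta\geq0$. If $\varepsilon_k\to0$ and $\mathcal F_{\varepsilon_k}(u_k)$ is bounded, then along a subsequence*

$$u_k\to1-2\chi_E\ \text{ in }L^1,\qquad\mu^{\varepsilon_k}_{u_k}\rightharpoonup c_0\mu.\tag{4.1}$$

*Moreover, for every $\delta>0$ there are open sets $E_k\to E$ in $L^1$ and compact sets $Z_k$ such that:*

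1. *$Z_k$ is covered by at most $C_\delta\varepsilon_k^{3-n}$ balls of radius $C_\delta\varepsilon_k$;*
2. *$\Sigma_k=\partial E_k\setminus Z_k$ is smooth, and $\limsup_k\big[\int_{\Sigma_k}h(A)\,d\mathcal H^m-\mathcal F_{\varepsilon_k}(u_k)\big]\le\delta$;*
3. *every weak limit point of $\mathcal H^m\llcorner\Sigma_k$ is within $\delta$ of $\mu$ in total variation.*

**Theorem 4.2 (Γ-limit on smooth sets).** *Let $n\ge2$ and let $E\Subset\Omega$ be of class $C^2$. Then*

$$\big[\Gamma(L^1)\text{-}\lim_{\varepsilon\to0}\mathcal F_\varepsilon\big](1-2\chi_E)=\mathcal W(E).$$

**Theorem 4.3 (Full Γ-limit).** *Let $n\in\{2,3\}$. With respect to the convergence (4.1), $\mathcal F_\varepsilon$ Γ-converges to $\overline{\mathcal W}(E,\mu)$. In particular, its $\Gamma(L^1)$-limit is $\overline{\mathcal W}(E)$ at every function $1-2\chi_E$, and $+\infty$ elsewhere.*

**Corollary 4.4 (Minimum problems).** *Let $n\in\{2,3\}$, and let $\Phi:\mathbb R^2\to\mathbb R$ be continuous and bounded below. Then*

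$$\lim_{\varepsilon\to0}\ \inf_u\Big\{\mathcal F_\varepsilon(u)+\Phi\Big(\frac{\mathcal P_\varepsilon(u)}{c_0},\int_\Omega\frac{1-u}2\Big)\Big\}=\inf_{E\Subset\Omega\text{ smooth}}\big\{\mathcal W(E)+\Phi(\mathcal H^m(\partial E),|E|)\big\}.$$

*Almost minimizers converge, up to subsequences, to minimizers of the relaxed problem.*

If $\Phi$ grows superlinearly in the area, as the usual penalizations do, the restriction on $\sigma$ is immaterial: a multiple of the area can be moved from $\Phi$ to $\mathcal F_\varepsilon$.

**Corollary 4.5 (Relaxed Willmore functional).** *Let $n\in\{2,3\}$, $b=0$ and $\sigma>0$. There is a choice $\theta=\theta(\varepsilon)\to0$ for which $\mathcal F_\varepsilon$ Γ-converges, on all of $L^1(\Omega)$, to the relaxation of $c_0\int_{\partial E}(\sigma+H^2)\,d\mathcal H^m$.*

Let $\mathcal G$ denote (1.2) on the real line with $\varepsilon=1$. We call $\mathcal G$ *stable* if $\mathcal G(u)\ge0$ whenever $u-1\in H^2(\mathbb R)$. A *tensionless interface* is a function $u_*\in q+H^2(\mathbb R)$ with $\mathcal G(u_*)=0$. A dilation multiplies $(g_0,g_2)$ by $\lambda^2$ and $(f_0,f_2)$ by $\lambda^4$, for some $\lambda>0$.

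**Theorem 4.6 (Admissible coefficients).** *Let $f_2>0$. Then $\mathcal G$ is stable and has a tensionless interface if and only if, after a dilation, (1.3) holds with $0\le\theta<2/5$. If $\mathcal G$ is not stable, the Γ-limit of $\mathcal G_\varepsilon$ is $-\infty$ at every function $1-2\chi_E$, in every dimension.*

## 5. Proof of Theorem 4.1

Until Section 5.2 we work in the rescaled variables of (2.1).

**Lemma 5.1.** *For $0\le\theta<2/5$,*

$$\int\big[w^2+2\theta(1-5u^2)(r^2+p^2)\big]=\int\mathfrak e,$$

*where $\mathfrak e\ge0$ and, on $\{|u|<1\}$,*

$$\mathfrak e=(1-2\theta)w^2+\theta(\operatorname{tr}N)^2+\theta|N|^2+2\theta(2r+p)Y^2.\tag{5.1}$$

*If $\theta>0$, then*

$$|N|^2+Y^2+w^2+u^2(r^2+p^2)\chi_{\{|u|\ge1\}}\le C\mathfrak e.\tag{5.2}$$

*Proof.* We have $(2r+p)Y^2=2r^3-3pr^2+p^3$ and $\operatorname{div}(ur\nabla u)=r^3+ur(\Delta u+\nabla^2u\,\nu\cdot\nu)$. Therefore

$$(\operatorname{tr}N)^2+|N|^2+2(2r+p)Y^2=(\Delta u)^2+|\nabla^2u|^2+(14u^2-6)r^2+2p^3+4\operatorname{div}(ur\nabla u).$$

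Since $\int|\nabla^2u|^2=\int(\Delta u)^2$, the integral of the right-hand side is twice the energy (1.2) with coefficients (1.3) and $\theta=1/2$. The energy is affine in $\theta$, so it equals the integral of (5.1) over $\mathbb R^n$.

Since $W'(\pm1)=0$, we may integrate by parts on $\{|u|\ge1\}$ and replace $w^2$ there by $(\Delta u)^2+2W''(u)r^2+4u^2p^2$. On this set we accordingly define

$$\mathfrak e=(1-2\theta)\big[(\Delta u)^2+2W''(u)r^2\big]+\theta(\operatorname{tr}N)^2+\theta|N|^2+2\theta r^2(2r+3|p|)+p^2\big[(4-10\theta)u^2+2\theta\big].$$

All the terms are nonnegative, and $W''(u)\ge4u^2$. Estimate (5.2) follows from these formulas, from $2uY=\operatorname{tr}N-w$ and from $Y^2=pY^2+u^2Y^2$. ∎

By (2.1) and (5.2), the second term of (1.4) is at most $C|b|(\mathcal P_\varepsilon\mathcal G^\theta_\varepsilon)^{1/2}$ in absolute value. We fix $C_\theta$ so large that

$$\mathcal F_\varepsilon\ge c(\mathcal G_\varepsilon^\theta+\mathcal P_\varepsilon),\qquad h(A)\ge c(1+|A|^2).$$

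Together with (A), this gives the first part of the theorem.

**Lemma 5.2.** *Let $B$ be a ball and suppose that $\int_B\mathfrak e(u_k)\to0$. Then a subsequence of $u_k$ converges in $H^1(B)$ to a constant $\pm1$ or to $q(e\cdot x+a)$, with $|e|=1$ and $a\in\mathbb R$.*

*Proof.* By (5.2), $|u_k|+r_k+|\nabla^2u_k|\le C(1+\mathfrak e(u_k)^{1/2})$. So we may assume that $u_k\to u$ weakly in $H^2$, strongly in $H^1$, and almost everywhere together with the gradients. The limit satisfies $|\nabla u|=1-u^2$. By Gronwall's lemma, either $u\equiv\pm1$ or $|u|<1$ everywhere.

In the second case $\nabla u\ne0$ almost everywhere, and we can pass to the limit in $N_k\to0$ to get $\nabla^2u=-2up\,\nu\otimes\nu$. Hence $\operatorname{artanh}u$ has a unit gradient and a vanishing Hessian. ∎

Fix a radial, radially nonincreasing function $0\le\psi_1\in C_c^\infty(B_1)$ with $\int_{\mathbb R^m}\psi_1(x',0)\,dx'=1$. For large $L$ put

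$$\psi(x)=L^{-m}\psi_1(x/L),\qquad I(t)=\int_{\mathbb R^m}\psi(x',t)\,dx'.$$

Then $0\le I\le1$, $|I(t)-1|\le C|t|/L$ and $|\nabla\psi|\le CL^{-m-1}$. Here and below, constants denoted by $C$ do not depend on $L$. Define

$$\Theta(s)=\int_0^s(1-\tau^2)_+\,d\tau,\qquad U=\psi*\Theta(u),\qquad\mathfrak m(x)=L^{-m}\int_{B_{3L}(x)}\mathfrak e.$$

If $u=q(e\cdot x+a)$, then $U$ is an odd function of $e\cdot x+a$ with positive derivative.

**Lemma 5.3.** *For every large $L$ there is $\eta>0$ with the following property. If $U(x)=0$ and $\int_{B_{3L}(x)}\mathfrak e<\eta$, then $\nabla U(x)\neq0$, and the curvature of $\{U=0\}$, oriented by $\nabla U$, satisfies at $x$*

$$Q(A)\le\psi*\mathfrak e+\frac CL\,\mathfrak m,\qquad|c_0H-\psi*(pw)|\le\frac CL\,\mathfrak m^{1/2}.\tag{5.3}$$

*Proof.* Fix $L$, take $x=0$ and write $B=B_{3L}$. Consider functions $u_k$ with $U_k(0)=0$ and $\omega_k^2:=\int_B\mathfrak e(u_k)\to0$. If $\omega_k=0$, then $u_k$ is a flat profile in $B$ and (5.3) is trivial, so assume $\omega_k>0$. We show that a subsequence satisfies (5.3) for large $k$, with a constant independent of $L$ and of the sequence. The lemma then follows by contradiction.

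*Step 1: linearization.* Write $t=x_n$. By Lemma 5.2 and the condition $U_k(0)=0$, we may rotate each $u_k$ so that $u_k\to q(t)$ in $H^1(B)$ and

$$\int_Bp(u_k)_+\,\partial_iu_k=0\qquad(i<n).\tag{5.4}$$

In particular $\nu_k\to e_n$ in measure and $|B\cap\{|u_k|\ge1\}|\to0$.

The field $G=\nabla u-pe_n$ satisfies $G-Ye_n=r(\nu-e_n)$, and hence

$$\nabla G=N-2u(G-Ye_n)\otimes\nu,\qquad Y-G_n=\tfrac12|G-Ye_n|\,|\nu-e_n|.\tag{5.5}$$

On $\{|u|\ge1\}$ we have $|u|(|G|+|Y|)\le C\mathfrak e^{1/2}$. Consequently $\|G_k\|_{H^1(B)}\le C\lambda_k$, where $\lambda_k=\|G_k\|_{L^2(B)}+\omega_k$. By (5.5), any weak limit $(\hat G,\hat N,\hat Y)$ of $(G_k,N_k,Y_k)/\lambda_k$ satisfies

$$\nabla\hat G=\hat N-2q(\hat G-\hat Ye_n)\otimes e_n,\qquad\hat G_n=\hat Y.\tag{5.6}$$

Suppose that $\omega_k/\lambda_k\to0$ along a subsequence. Then $\hat N=0$ and $\hat Y=0$, while $\|\hat G\|_2=1$ by Rellich's theorem. By (5.6), $\hat G$ is $\dot q$ times a constant vector orthogonal to $e_n$. This contradicts (5.4).

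We may therefore normalize by $\omega_k$ instead of $\lambda_k$. The limits still satisfy (5.6), and $\|\hat N\|_2+\|\hat Y\|_2\le C$. Setting $\beta_i=\hat G_i/\dot q$ for $i<n$, we can rewrite (5.6) as

$$\hat N_{ij}=\dot q\,\partial_j\beta_i,\qquad\hat N_{in}=\dot q\,\partial_t\beta_i\quad(i,j<n),\qquad\hat N_{nn}=\partial_t\hat Y.\tag{5.7}$$

Weak lower semicontinuity, applied to each square in (5.1), gives

$$\liminf_k\omega_k^{-2}\int\psi\,\mathfrak e(u_k)\ge\int\psi\,\mathfrak q_t(\hat N,\hat Y).\tag{5.8}$$

*Step 2: the curvature of $\{U_k=0\}$.* For $i<n$ we have $\partial_iU_k=\psi*(p(u_k)_+G_{k,i})$. This function and its derivatives are $O(\omega_k)$ at the origin. Also, $\partial_nU_k(0)\to\int\psi\dot q^2=c_0+O(1/L)$, and $\partial_{nn}U_k(0)$ is bounded. So the normal at the origin is $e_n+O(\omega_k)$.

Let $\hat N'$ be the upper left $m\times m$ block of $\hat N$. From $A=P\nabla^2U\,P/|\nabla U|$ we obtain

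$$\frac{A_k(0)}{\omega_k}\to\hat A:=\frac{\int\psi\dot q\,\hat N'}{\int\psi\dot q^2},\qquad|\hat A|\le CL^{-m/2}.\tag{5.9}$$

Moreover $|pw|\le C\mathfrak e$ on $\{|u|\ge1\}$, so

$$\frac1{\omega_k}\int\psi\,p(u_k)w_k\to\int\psi\dot q\,(\operatorname{tr}\hat N-2q\hat Y)=\int\psi\dot q\operatorname{tr}\hat N'-\int\partial_t\psi\,\dot q\hat Y.$$

The last expression equals $c_0\operatorname{tr}\hat A+O(L^{-1-m/2})$. Since $\mathfrak m(0)=L^{-m}\omega_k^2$, this proves the second inequality in (5.3).

*Step 3: the sharp constant.* Let $\bar Y=(\operatorname{tr}\hat A)\,y_\theta$ and $\bar N=\dot q\hat A+\dot{\bar Y}e_n\otimes e_n$ be the optimal pair in (2.2). By its Euler–Lagrange equation, the bilinear form associated with $\mathfrak q_t$ can be written as

$$\mathfrak q_t(\bar N,\bar Y;N,Y)=S(t):N'+\alpha(t)N_{nn}+\dot\alpha(t)Y,\qquad|S|+|\alpha|\le C|\hat A|e^{-c|t|}.$$

Put $\bar S=c_0^{-1}\int\dot qS\,dt$. Testing with $(\bar N,\bar Y)$ shows that $c_0\bar S:\hat A=Q(\hat A)$. The function

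$$T(t)=\int_{-\infty}^t\dot q\,(S-\dot q\bar S)$$

vanishes at $\pm\infty$, so $|T|\le C|\hat A|\,\dot q\,e^{-c|t|}$. Using (5.7) and integrating by parts, we find

$$\int\psi\,(\alpha\hat N_{nn}+\dot\alpha\hat Y)=-\int\partial_t\psi\,\alpha\hat Y,$$

$$\int\psi\,(S-\dot q\bar S):\hat N'=\sum_{i,j<n}\int\psi\,\dot T_{ij}\partial_j\beta_i=\sum_{i,j<n}\int\frac{T_{ij}}{\dot q}\big(\partial_j\psi\,\hat N_{in}-\partial_t\psi\,\hat N_{ij}\big).$$

By the Cauchy–Schwarz inequality and (5.9), both integrals are $O(L^{-1-m})$. Furthermore, $\int\psi\dot q\,\bar S:\hat N'$ and $\int\psi\,\mathfrak q_t(\bar N,\bar Y)$ both equal $Q(\hat A)+O(L^{-1-m})$. Since $\mathfrak q_t\ge0$,

$$\int\psi\,\mathfrak q_t(\hat N,\hat Y)\ge2\int\psi\,\mathfrak q_t(\bar N,\bar Y;\hat N,\hat Y)-\int\psi\,\mathfrak q_t(\bar N,\bar Y)\ge Q(\hat A)-CL^{-1-m}.$$

With (5.8) and (5.9), this gives the first inequality in (5.3). ∎

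### 5.1. Integration of the pointwise estimates

Set $\mathcal E=\int\mathfrak e$, $\mathcal M=\int(r^2+p^2)$, and

$$Z=\Big\{x:\int_{B_{3L}(x)}\mathfrak e\ge\eta\Big\},\qquad\Sigma=\{U=0\}\setminus Z,\qquad\Psi(y)=\int_\Sigma\psi(x-y)\,d\mathcal H^m(x).$$

A maximal $6L$-separated subset of $Z$ has at most $\mathcal E/\eta$ points. Hence $Z$ is covered by at most $\mathcal E/\eta$ balls of radius $6L$.

By Lemma 5.2 we can decrease $\eta$ so that, for each $x\in\Sigma$, $u$ is as close as we wish in $H^1(B_{3L}(x))$ to a flat profile vanishing at $x$. Then $U$ is smoothly close to the corresponding one-dimensional function in $B_{2L}(x)$. Thus:

**(G)** In $B_{2L}(x)$ the set $\{U=0\}$ is a single graph, $C^2$-close to a hyperplane through $x$. Its higher derivatives are bounded in terms of $L$ only.

For small $\eta$ we obtain

$$\Psi\le1+\tfrac1L,\qquad\mathcal H^m(\Sigma\cap B_{8L}(y))\le CL^m\ \text{ for all }y,\qquad|\psi*p^2-c_0|\le\tfrac CL\ \text{ on }\Sigma.\tag{5.10}$$

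Fubini's theorem then gives $\int_\Sigma\mathfrak m\le C\mathcal E$ and $\mathcal H^m(\Sigma)\le C\mathcal M$. By (5.3),

$$\int_\Sigma Q(A)\le\int\Psi\mathfrak e+\frac CL\int_\Sigma\mathfrak m\le\Big(1+\frac CL\Big)\mathcal E.\tag{5.11}$$

Next we show that $\Sigma$ accounts for almost all of the diffuse area:

$$\int|1-\Psi|\,p^2\le\mathcal R:=CL^{-1/2}\mathcal M+C_L\mathcal E.\tag{5.12}$$

Let $\bar u(y)$ be the mean of $u$ on the ball of radius $L^{-2}$ around $y$, and let $\eta'\le\eta$ be small depending on $L$. We split $\mathbb R^n$ into four regions.

(i) *The set $\{|u|>1-1/L\}$.* As in [24], let $\phi=W'$ for $|s|\ge1-1/L$, and let $\phi$ be linear in between. Then $\phi'\ge-4/L$ and $\phi^2\le\phi W'$. The identity

$$\int\big[\phi'(u)r^2+\phi(u)W'(u)\big]=-\int\phi(u)w$$

gives $\int\phi(u)W'(u)\le8\mathcal M/L+C\mathcal E$. This suffices, since $p^2\le\phi(u)W'(u)$ on this region.

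(ii) *The remaining points where $|\bar u|>1-1/(2L)$.* They have measure at most $4L^2\int|u-\bar u|^2\le CL^{-2}\mathcal M$.

(iii) *The remaining points $y$ where $\int_{B_{5L}(y)}\mathfrak e\ge\eta'$.* They have measure at most $C_L\mathcal E$.

(iv) *All other points $y$.* Here $B_{2L}(y)\cap Z=\emptyset$. By Lemma 5.2, $u$ is close in $B_{5L}(y)$ to $q(e\cdot(x-y)+a)$ with $|a|\le C\log L$. Hence $\Psi(y)$ is within $1/L$ of $I(a)$, and $|1-\Psi(y)|\le CL^{-1}\log L$.

This proves (5.12). Combining it with (5.3) and (5.10), we get, for every Lipschitz function $\varphi$,

$$\Big|c_0\int_\Sigma H-\int pw\Big|\le C(\mathcal R\mathcal E)^{1/2},\qquad\Big|c_0\int_\Sigma\varphi-\int\varphi\,p^2\Big|\le C\mathcal R\|\varphi\|_\infty+CL\mathcal M\operatorname{Lip}\varphi.\tag{5.13}$$

Finally, $\int|r^2-p^2|\le C(\mathcal E\mathcal M)^{1/2}$ by (5.2).

### 5.2. Conclusion

Apply the construction to $u_k(\varepsilon_k\,\cdot)$, for which $\mathcal E\le C\varepsilon_k^{3-n}$ and $\mathcal M\le C\varepsilon_k^{1-n}$. Then scale back and let $E_k=\{U_k<0\}$.

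Up to a positive factor, $U_k$ is a mollification of $\Theta(u_k)$ at scale $L\varepsilon_k$. Hence $E_k\to E$ in $L^1$. Assertion 1 is the covering of $Z$. By (2.1), (5.11) and (5.13), assertions 2 and 3 hold with $CL^{-1/4}$ in place of $\delta$. It remains to take $L$ large. ∎

We shall also use the cut-off functions

$$\chi_k=\min\big\{1,\big(\operatorname{dist}(\cdot,Z_k)/(L\varepsilon_k)-1\big)_+\big\}.$$

By assertion 1 and (5.10), for fixed $L$,

$$\int_{\Sigma_k}|\nabla\chi_k|\,d\mathcal H^m=O(\varepsilon_k),\qquad\int_{\mathbb R^n}\big(|\nabla\chi_k|+1-\chi_k\big)\,dx=O(\varepsilon_k^2).\tag{5.14}$$

## 6. Proof of Theorem 4.2

Let $d$ be the signed distance from $\partial E$, negative in $E$.

### 6.1. Lower bound

Let $u_k\to1-2\chi_E$ have bounded energy, and let $\Sigma_k$ be given by Theorem 4.1. Apply (B) to the images of $\chi_k\mathcal H^m\llcorner\Sigma_k$ under $x\mapsto(x,\nu(x))$. We obtain a measure $V$ on $\mathbb R^n\times\mathbb S^m$ and a matrix field $A\in L^2(V)$ with

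$$\int h(A)\,dV\le\liminf_k\mathcal F_{\varepsilon_k}(u_k)+\delta,$$

provided we start from a subsequence realizing the lower limit. By (5.14), the divergence theorems on $\Sigma_k$ and on $E_k$ pass to the limit:

$$\int\big[P\nabla_x\varphi+A\nabla_\nu\varphi-(\operatorname{tr}A)\,\nu\varphi\big]dV=0,\qquad\int\phi(x)\,\nu\,dV=\int_{\partial E}\phi\,\nabla d\,d\mathcal H^m,\tag{6.1}$$

for all $\varphi(x,\nu)$ and $\phi(x)$ of class $C_c^1$.

We identify $A$ on $\partial E$ by Stampacchia's truncation argument. Let $\xi(x,\nu)$ be of class $C^1$, and let $\vartheta\in C_c^1(\mathbb R)$ satisfy $\vartheta(0)=0$ and $\vartheta'(0)=1$. Test the first identity in (6.1) with $\tau\vartheta(\xi/\tau)\varphi$ and let $\tau\to0$. We find

$$P\nabla_x\xi+A\nabla_\nu\xi=0\qquad V\text{-a.e. on }\{\xi=0\}.$$

The choice $\xi=d$, near $\partial E$, shows that $\nu=\pm\nabla d$ almost everywhere on $\partial E\times\mathbb S^m$. The second identity in (6.1) then implies $V\ge(\mathcal H^m\llcorner\partial E)\otimes\delta_{\nabla d}$. The choices $\xi=\nu_i-\partial_id$ show that $A=\nabla^2d$ almost everywhere for this last measure.

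Since $h\ge0$, it follows that $\int h(A)\,dV\ge\mathcal W(E)$. Now let $\delta\to0$.

### 6.2. Upper bound

By approximation in $C^2$ we may suppose that $E$ is smooth. Take $y\in C_c^\infty(\mathbb R)$ and put $z(t)=\int_0^ty/\dot q$. In a fixed tubular neighbourhood of $\partial E$ define

$$u_\varepsilon=q\big(t+\varepsilon\,\Delta d\;z(t)\big),\qquad t=d/\varepsilon.$$

Join this function to $\pm1$ by a fixed cut-off, which produces exponentially small errors. The rescaled quantities are

$$Y=\varepsilon\,\Delta d\;y+O(\varepsilon^2\dot q),\qquad N=\varepsilon\big[\dot q\,\nabla^2d+\Delta d\;\dot y\,\nabla d\otimes\nabla d\big]+O(\varepsilon^2\dot q).$$

By Lemma 5.1 and the coarea formula, $\mathcal G_\varepsilon^\theta(u_\varepsilon)$ converges to the integral over $\partial E$ of the expression in (2.2), evaluated at $Hy$.

Since $\int\dot q(\dot y-2qy)\,dt=0$, the second term of (1.4) converges to $c_0b\int_{\partial E}H$. Also $u_\varepsilon\to1-2\chi_E$ and $\mu^\varepsilon_{u_\varepsilon}\rightharpoonup c_0\mathcal H^m\llcorner\partial E$. Letting $y\to y_\theta$ in $H^1$ and taking a diagonal sequence, we obtain the same two convergences together with $\mathcal F_\varepsilon(u_\varepsilon)\to\mathcal W(E)$. ∎

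## 7. Proofs of Theorem 4.3 and of Corollaries 4.4 and 4.5

The following lemma allows us to remove $Z_k$ when $n=3$. Write $\mathcal C_s=\{|x'|<s,\ |x_3|<s\}$.

**Lemma 7.1.** *Let $S$ be a smooth, properly embedded surface without boundary in $\mathbb R^3\setminus\overline B_{R_0}$, such that*

$$\sup_S|A|+\int_S|A|^2+\sup_{R\geq1}R^{-2}\mathcal H^2(S\cap B_R)<\infty.$$

*Then there are $R_j\to\infty$ and an integer $J\ge0$ with the following property. After a rotation, $(S/R_j)\cap(\mathcal C_3\setminus\overline{\mathcal C_1})$ consists of the graphs of functions $v^j_1<\dots<v^j_J$ on $\{1<|x'|<3\}$, and $\|v_i^j\|_{C^1}+\|\nabla^2v_i^j\|_{L^2}\to0$ as $j\to\infty$.*

*Proof.* A summable sequence $a_i\ge0$ satisfies $\liminf ia_i=0$. Applying this to the energies of a fixed number of consecutive dyadic shells, we find $R_j\ge j$ with $R_j/j\to\infty$ and

$$\log R_j\int_{S\cap\{R_j/j<|x|<jR_j\}}|A|^2\to0.\tag{7.1}$$

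Let $x\in S$ with $2R_j/j\le|x|\le jR_j/2$. Suppose that a piece of $S$ through $x$ is the graph of a function $v$, with $|\nabla v|\le1$, over the disc $D\subset T_xS$ of centre $x$ and radius $\varrho\le|x|/4$. By the potential estimate [14, Lemma 7.16], split at distance $1/R_j$,

$$\operatorname*{osc}_D\nabla v\le C\sup_{y\in D}\int_D\frac{|\nabla^2v(z)|}{|y-z|}\,dz\le\frac C{R_j}\sup_S|A|+C(\log R_j)^{1/2}\|\nabla^2v\|_{L^2(D)}.$$

By (7.1), the right-hand side tends to zero, uniformly in $x$ and $\varrho$. The gradient of $v$ vanishes at the centre, so by continuation the graph extends to $\varrho=|x|/4$, with slope $o(1)$.

The area bound limits the number of such sheets. Hence a subsequence of $S/R_j$ converges in $C^1_{\rm loc}(\mathbb R^3\setminus\{0\})$, with finite multiplicity, to a locally finite union of planes. A transversal intersection would persist for large $j$, so the planes are parallel. We may take them to be horizontal.

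After multiplying all the $R_j$ by a small constant, no limit plane other than $\{x_3=0\}$ meets $\mathcal C_4$. Over the annulus the sheets are ordered by height, and are therefore single-valued graphs. The estimate of their Hessians follows from (7.1). ∎

### 7.1. Proof of Theorem 4.3

The upper bound follows from Section 6.2 by a diagonal argument. This is legitimate because the energy controls the area, and weak convergence of bounded measures on $\overline\Omega$ is metrizable.

For the lower bound, let (4.1) hold with $\mathcal F_{\varepsilon_k}(u_k)\to\ell<\infty$. Fix $\delta>0$ and apply Theorem 4.1. We claim that, along a subsequence, there are smooth sets $\tilde E_k\to E$ with

$$\limsup_k\mathcal W(\tilde E_k)\le\ell+2\delta,\qquad\big\|\mathcal H^m\llcorner\partial\tilde E_k-\mathcal H^m\llcorner\Sigma_k\big\|\to0.\tag{7.2}$$

If $n=2$, the number of balls covering $Z_k$ is $O(\varepsilon_k)$. So $Z_k$ is empty for large $k$, and we take $\tilde E_k=E_k$.

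If $n=3$, the number of balls is bounded. Along a subsequence they form finitely many clusters of diameter $O(\varepsilon_k)$, whose mutual distances are much larger than $\varepsilon_k$. Consider one cluster, translate it to the origin and rescale by $1/\varepsilon_k$, so that it lies in a fixed ball $B_{R_0}$.

By (G), a subsequence of $\Sigma_k$ converges smoothly and with multiplicity one, outside $\overline B_{R_0}$, to a properly embedded surface $S$ with bounded curvature. By scale invariance $\int_S|A|^2<\infty$.

To bound the area growth we follow Simon [25]. The field $X=x/\max(|x|,R)^2$ satisfies

$$|X|\le1/R,\qquad\operatorname{div}_{\Sigma_k}X\ge|X\cdot\nu|^2+R^{-2}\chi_{B_R}.$$

The divergence theorem for $\chi_kX$ and the rescaled form of (5.14) give, for $R\ge1$,

$$R^{-2}\int_{\Sigma_k\cap B_R}\chi_k\le\frac14\int_{\Sigma_k}H^2+\frac1R\int_{\Sigma_k}|\nabla\chi_k|\le C_\delta.$$

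Thus Lemma 7.1 applies to $S$.

Fix a large $j$. For large $k$, the surface $\Sigma_k/R_j$ also consists, in $\mathcal C_{5/2}\setminus\overline{\mathcal C}_{5/4}$, of graphs $v_1<\dots<v_J$ that are small in $C^1\cap H^2$. Choose small constants $a_1<\dots<a_J$, and a cut-off function $\zeta(x')$ equal to $0$ for $|x'|\le4/3$ and to $1$ for $|x'|\ge5/3$. Inside $\mathcal C_2$, replace $\partial E_k/R_j$ by the graphs of

$$\zeta v_i+(1-\zeta)a_i,\qquad i=1,\dots,J.$$

These graphs are disjoint. Assigning the two phases alternately to the regions between them extends $E_k$ smoothly across the cylinder, which contains the whole cluster.

The integral of $|A|^2$ over the new pieces is scale invariant, and is as small as we wish if $j$ is large. In the original variables, the added and removed areas are $O(\varepsilon_k^2)$ and the change in volume is $O(\varepsilon_k^3)$. Since $0\le h\le C(1+|A|^2)$, doing this for every cluster proves (7.2).

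The sets $\tilde E_k$ lie within distance $O(\varepsilon_k)$ of $\Omega$. Flowing for a time $O(\varepsilon_k)$ along a smooth field that points inward on $\partial\Omega$ brings them inside $\Omega$, without changing any of the limits.

Hence $\overline{\mathcal W}(E,\mu_\delta)\le\ell+2\delta$ for some $\mu_\delta$ with $\|\mu_\delta-\mu\|\le\delta$. Letting $\delta\to0$ and using the lower semicontinuity of $\overline{\mathcal W}$, we get $\overline{\mathcal W}(E,\mu)\le\ell$. The $L^1$ statement follows from this and the compactness in Theorem 4.1. ∎

### 7.2. Proofs of the corollaries

The term $\Phi$ is continuous under the convergence (4.1). Corollary 4.4 therefore follows from Theorems 4.1 and 4.3.

For Corollary 4.5, write $Q_\theta$ and $\overline{\mathcal W}_\theta$ to display the parameter. By (2.3),

$$Q_\theta\ge c_0(1-\theta-\theta^2)H^2,\qquad Q_\theta\to c_0H^2\quad\text{as }\theta\to0.$$

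So $\overline{\mathcal W}_\theta$ Γ-converges to the relaxation of $c_0\int(\sigma+H^2)$.

Let $\hat\Theta(s)=\int_0^s|1-\tau^2|\,d\tau$. For $\varepsilon\le1$, all the functionals involved dominate

$$\frac\sigma2\Big(|D\hat\Theta(u)|(\Omega)+\int_\Omega W(u)\Big),$$

whose sublevel sets are compact in $L^1$. Apply (C) to the lower semicontinuous envelopes and take a diagonal family. ∎

## 8. Proof of Theorem 4.6

The notation introduced in this section is local to it. If (1.3) holds with $0\le\theta<2/5$, stability follows from Lemma 5.1. Moreover $\mathcal G(q)=0$, because $\int_{-1}^1(1-5s^2)(1-s^2)\,ds=0$.

Conversely, let $\mathcal G$ be stable and let $u_*$ be a tensionless interface. Write

$$g(s)=g_0+g_2s^2,\qquad f(s)=(1-s^2)^2(f_0+f_2s^2),\qquad g_1=g_0+g_2,\qquad f_1=f_0+f_2.$$

Testing with long plateaus at height $0$ gives $f_0\ge0$, so $f_1>0$. By symmetry, $\mathcal G\ge0$ on $-1+H^2$. Gluing to a distant reflected copy of $u_*$ shows that $\mathcal G\ge0$ on $q+H^2$ as well. Thus $u_*$ is a minimizer, and solves the Euler–Lagrange equation.

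*Step 1: $u_*$ is increasing.* Suppose that $u_*'(t_0)=0$. The energies of the two functions $u_*(t_0\pm|t|)$ are nonnegative and add up to $0$. So both are minimizers, hence smooth, and $u_*'''(t_0)=0$. By uniqueness for the differential equation, $u_*$ is even about $t_0$, which is impossible.

*Step 2: $u_*$ has no slow tail.* The positive function $v=1-u_*$ solves a linear equation whose coefficients converge, as $t\to+\infty$, to those of

$$v''''-g_1v''+4f_1v=0.$$

Normalized translates of $v$ converge to a nontrivial nonnegative solution of this equation, so there is a real characteristic root. As $f_1>0$, the roots are $\pm\lambda_1,\pm\lambda_2$ with $0<\lambda_1\le\lambda_2$.

By the standard asymptotics near a hyperbolic equilibrium [8, Chapter 13], one of the following holds with $a>0$. The expansions may be differentiated.

- (a) $\lambda_1<\lambda_2$ and $v\sim ae^{-\lambda_1t}$.
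- (b) $\lambda_1=\lambda_2$ and $v=(at+a')e^{-\lambda_1t}$, up to an exponentially smaller term.
- (c) $v\sim ae^{-\lambda_2t}$.

Consider the even function $u_T(t)=1-v(T+t)-v(T-t)$, and expand its energy on $t<0$ around $u_*(T+\cdot)$. The term of order zero is minus the energy of $u_*$ on $(T,\infty)$. It cancels the second variation, up to cubic errors. The first variation reduces to boundary terms, and we obtain

$$\mathcal G(u_T)=4\big(g_1vv'-v'v''-vv'''\big)(T)+O(e^{-5\lambda_1T/2}).$$

In case (a) the bracket is asymptotic to $a^2\lambda_1(\lambda_1^2-\lambda_2^2)e^{-2\lambda_1T}$. In case (b) it is asymptotic to $-4a^2\lambda_1^2Te^{-2\lambda_1T}$. Both are negative, contradicting stability. So (c) holds.

Dilate so that $\lambda_2=2$. Then $f_1=\lambda_1^2$ and $g_1=f_1+4$. No mode decays faster than $e^{-2t}$, so the solution in (c) is unique up to translation. It is a convergent power series in $e^{-2t}$, since $2l$ is not a characteristic root for $l\ge2$. Uniqueness also shows that $-u_*(-t)$ is a translate of $u_*$. Hence $u_*'=\pi(u_*)$ with $\pi$ even, and

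$$\pi(s)^{3/2}=x^{3/2}Z(x),\qquad x=1-s^2,$$

where $Z$ is positive and analytic on $[0,1]$, and $Z(0)=1$.

*Step 3: $Z$ is constant.* We use the reduction of order of Peletier and Troy [23]. In terms of $\Pi=\pi^{3/2}$, the energy of an increasing profile is

$$\int_{-1}^1\Big(\tfrac49\Pi'^2+g\Pi^{2/3}+f\Pi^{-2/3}\Big)ds.$$

Minimality gives

$$\Pi''=F(s,\Pi):=\tfrac34\big(g\Pi^{-1/3}-f\Pi^{-5/3}\big),\qquad\int\big(\varphi'^2+F_\Pi\,\varphi^2\big)\,ds\ge0\tag{8.1}$$

for all Lipschitz $\varphi$ with compact support in $(-1,1)$.

With $D=x\,d/dx$ and $\xi=x/(1-x)$, the equation in (8.1) becomes

$$4D^2Z+(8-2\xi)DZ=k_0(Z)+\xi k_1(Z),\tag{8.2}$$

where

$$k_0(Z)=\tfrac34\big(g_1Z^{-1/3}-f_1Z^{-5/3}\big)-3Z,\qquad k_1(Z)=\tfrac34\big(g_0Z^{-1/3}-f_0Z^{-5/3}\big)+3Z.$$

Here $k_0(1)=0$, $k_0'(1)=\lambda_1^2-4\le0$, and $Z^{1/3}k_1(Z)$ is increasing. Let $\zeta=DZ$. Evaluating (8.2) at the two ends gives

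$$Z'(0)=\frac{k_1(1)}{12-k_0'(1)},\qquad2\zeta+k_1(Z)=0\quad\text{at }x=1.\tag{8.3}$$

Suppose that $k_1(1)\neq0$. Near $x=0$ the function $\zeta$ has the sign of $k_1(1)$. As long as it keeps this sign, so does $k_1(Z)$. By (8.3), $\zeta$ must have a first zero $x_0=1-s_0^2\in(0,1)$.

Applying $D$ to (8.2), we find that $\varphi=x^{3/2}\zeta$ satisfies

$$\varphi''-F_\Pi\,\varphi=x^{1/2}s^{-2}\big(2\zeta+k_1(Z)\big)\qquad\text{for }s_0<s<1,$$

where primes denote derivatives in $s$. The right-hand side has the sign of $\varphi$. Moreover $\varphi(s_0)=0$, while $\varphi=O(x^{5/2})$ and $F_\Pi=O(x^{-2})$ as $s\to1$. Therefore

$$\int_{s_0}^1\big(\varphi'^2+F_\Pi\,\varphi^2\big)\,ds<0.$$

After a cut-off near $s=1$, this contradicts (8.1).

So $k_1(1)=0$. In (8.2), the first nonzero Taylor coefficient of $Z-1$, say of order $l$, would be annihilated by the factor $4l^2+8l-k_0'(1)>0$. Hence $Z\equiv1$, and $u_*$ is a translate of $q$.

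The relations $k_0(1)=k_1(1)=0$ say that $g_0=f_0-4$ and $g_2=f_2+8$. They give

$$0=\mathcal G(q)=2\int_{-1}^1\big(f_0+(f_2-4)s^2\big)(1-s^2)\,ds,$$

that is, $f_2=4-5f_0$. This is (1.3) with $\theta=f_0/2\in[0,2/5)$.

*Step 4: the unstable case.* If $\mathcal G$ is not stable, then $\mathcal G(u_0)<0$ for some $u_0\in1+C_c^\infty(\mathbb R)$. For large $R$, the function $u_0(|x|-R)$ has negative energy in $\mathbb R^n$.

A smooth set $E\Subset\Omega$ has approximations with $\mathcal G_\varepsilon=O(\varepsilon^{-2})$ that equal $1$ on a fixed ball. Insert in this ball $\lfloor\varepsilon^{1/2-n}\rfloor$ disjoint copies of $u_0(|x|/\varepsilon-R)$. The $L^1$ limit is unchanged, and the energy decreases by at least $c\,\varepsilon^{-5/2}$. General sets follow by density. ∎

## 9. Final comments

### 9.1. The rigidities

By (2.3),

$$\theta\le-\frac{\varkappa_G}{\varkappa_b}\le\frac{\theta}{1-\theta^2}<\frac12.$$

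So the condition $-1<\varkappa_G/\varkappa_b<0$, which is a hypothesis in [3], is here a consequence of the model. The term $4\theta^2\langle q\dot q,\mathcal L^{-1}(q\dot q)\rangle$ is the softening caused by the distortion of the profile, as described in [15]. In particular, the usual recovery sequence $q(d/\varepsilon)$ is not optimal for $\theta>0$ unless $H\equiv0$.

Step 2 of Section 8 is a rigorous form of the attraction found in [17]. Theorem 4.6 shows that a tensionless interface is compatible with stability only on the family (1.3).

For $\theta=1/5$ the operator $\mathcal L$ has constant coefficients. In this case (1.2) is, up to an additive constant, the sixth order Ginzburg–Landau functional for real chiral condensates at the onset of the solitonic phase; see [1].

### 9.2. What is left open

For $n\ge4$, the set $Z_k$ in Theorem 4.1 may have the size of a thin neighbourhood of a set of codimension two in the interface. We do not know whether it can be removed at no cost, so Theorem 4.3 remains open in those dimensions. Corollary 4.4 treats penalized area and volume, rather than exact constraints. Corollary 4.5 gives no explicit rate for $\theta(\varepsilon)$.
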